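\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ai}{Ai}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Convective instability of boundary layers]{On the convective nature of the instability of concave boundary layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

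\begin{abstract}
We prove that a concave shear layer over a nonslip wall, such as the Blasius layer, is not absolutely unstable for the two-dimensional linearized Navier--Stokes equations at large Reynolds number $R$. An $L^2$ perturbation that initially vanishes for $x<0$ stays bounded for all time in the region $x<c_0R^{-1/2}t$, and it decays at every fixed $x$. The Tollmien--Schlichting instability of these flows is therefore convective. The proof carries the direct resolvent method of Chen, Wu and Zhang for the Orr--Sommerfeld equation over to complex wave numbers.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Navier--Stokes equations in $\Omega=\R\times\R_+$, linearized around a parallel flow $(U(y),0)$:
\begin{equation}\label{LNS}
\left\{\begin{aligned}
&\pa_tv+U\pa_xv+(v_2U',0)+\nabla p-R^{-1}\Delta v=0,\\
&\nabla\cdot v=0,\qquad v|_{y=0}=0,\qquad v|_{t=0}=v_0 .
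\end{aligned}\right.
\end{equation}
Here $v=(v_1,v_2)$ is the perturbation of the velocity, $p$ is the pressure and $R$ is the Reynolds number. This system governs small perturbations of the Prandtl layer $(U(y/\sqrt\nu),0)$ when time and length are measured in units of $\sqrt\nu$. In that case $R=\nu^{-1/2}$. We write $v(t)=e^{-tL}v_0$ for $v_0\in L^2_\sigma(\Omega)$.

Much is known about \eqref{LNS} at a fixed real wave number $\al$. A concave profile is stable for the Euler equations, but viscosity destabilizes it at large $R$. Grenier, Guo and Nguyen \cite{GGN} constructed the growing modes, called Tollmien--Schlichting waves, with $\al\sim R^{-1/4}$ and growth rate of order $R^{-1/2}$. Masmoudi, Wang, Wu and Zhang \cite{MWWZ} constructed temporal and spatial modes in subsonic flow, for a class of profiles that contains the Blasius profile. The neutral curve is studied in \cite{CWZ2}, and in \cite{LWZ,WB} for plane Poiseuille flow. In the other direction, G\'erard-Varet, Maekawa and Masmoudi \cite{GMM,GMM1} proved that concave Prandtl layers are stable under perturbations of Gevrey class in $x$. Chen, Wu and Zhang \cite{CWZ} obtained stability in $L^\infty$ by a direct method, which builds on \cite{CLWZ}. They solve the Orr--Sommerfeld equation with a Navier-slip condition by using the multiplier $\bar\om/U''$, and they restore the nonslip condition by an Airy corrector.

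These results do not say where a localized perturbation grows. An unstable flow is called \emph{absolutely unstable} if some localized perturbation grows at a fixed position. It is called \emph{convectively unstable} if every localized perturbation is carried away and decays at each fixed position. The distinction comes from plasma physics \cite{Briggs}; see \cite{HM} for its role in fluid mechanics. It is not decided by the spectrum at real wave numbers. The theory of spatially growing waves \cite{Gaster65,AR}, on which the prediction of transition is based, presupposes the convective case.

Since the work of Gaster \cite{Gaster68,Gaster75}, the Blasius layer has been regarded as convectively unstable. The evidence comes from experiments \cite{GG} and from numerical tracking of the roots of the dispersion relation \cite{Brevdo}; see \cite{XLD} for recent numerical methods. The property is not automatic for wall layers, since Lingwood \cite{Lingwood} found an absolute instability of the layer on a rotating disk. We know of no proof of it for any unstable boundary layer. A proof has to control all roots of the dispersion relation for complex $\al$, from the longest waves to the shortest.

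This paper settles the question at large Reynolds number, for profiles satisfying the following {\bf concavity (C) condition}:
\begin{enumerate}
\item $U\in C^2([0,\infty))$, $U(0)=0$, $U'(0)=1$ and $U(y)\to1$ as $y\to\infty$.
\item There is $M>0$ such that $0\le -U''(y)\le M(1+y)^{-7}$ for $y\ge0$.
\end{enumerate}
The values $U'(0)=U(\infty)=1$ are normalizations. The Blasius profile, the error function, $\tanh y$ and $1-e^{-y}$ are all covered after rescaling $y$.

Our first theorem describes the solution behind a front that moves downstream.

\begin{theorem}\label{main}
Let $U$ satisfy (C). There are $R_0,c_0,C>0$, depending only on $U$, with the following property. Let $R\ge R_0$ and $V=c_0R^{-1/2}$, and let $v_0\in L^2_\sigma(\Omega)$ vanish for $x<0$. Then the solution of \eqref{LNS} satisfies
\begin{equation}\label{kernel}
\|v(t,x,\cdot)\|_{L^2(\R_+)}\le CR\int_0^\infty\frac{\|v_0(s,\cdot)\|_{L^2(\R_+)}}{Vt-x+s}\,ds
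\qquad\text{for } t>0,\ x<Vt .
\end{equation}
In particular,
\begin{equation}\label{upstream}
\sup_{t>0}\|v(t)\|_{L^2(\Omega\cap\{x<Vt\})}\le CR\,\|v_0\|_{L^2(\Omega)} .
\end{equation}
For each $x_0\in\R$, the quantity $\sup_{x\le x_0}\|v(t,x,\cdot)\|_{L^2(\R_+)}$ is $O(t^{-1/2})$ as $t\to\infty$. It is $O(t^{-1})$ if $v_0$ has compact support.
\end{theorem}

The second theorem concerns a periodic source switched on at $t=0$, which models the vibrating ribbon experiment. The response converges to a periodic state, and this state can grow in space only downstream.

\begin{theorem}\label{ribbon}
Let $U$ and $R$ be as in Theorem \ref{main}. Let $\beta\in\R\setminus\{0\}$, and let $f\in L^2_\sigma(\Omega)$ vanish for $x<0$. Let $v$ solve $\pa_tv+Lv=e^{i\beta t}f$ with $v(0)=0$. Put $\Omega_a=(a-1,a)\times\R_+$. There is a vector field $v_\beta$ such that, for each $x_0\in\R$,
\[
\sup_{a\le x_0}\|v_\beta\|_{L^2(\Omega_a)}<\infty,\qquad
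\sup_{a\le x_0}\|v(t)-e^{i\beta t}v_\beta\|_{L^2(\Omega_a)}=O(t^{-1/2})\quad\text{as }t\to\infty .
\]
\end{theorem}

\begin{remark}\label{rem}
We add some comments on the scope of these results.
\begin{enumerate}
\item Suppose that there is a mode with real wave number and growth rate $\gamma>0$, as in \cite{GGN}. For every $\gamma'<\gamma$, some datum in Theorem \ref{main} then has $\sup_te^{-\gamma't}\|v(t)\|_{L^2(\Omega)}=\infty$; see Section \ref{sec:proof}. Such a flow is unstable, and its instability is convective.

\item In the original variables, \eqref{upstream} bounds the solution in $\{x<c_0\nu^{1/4}t\}$ by $C\nu^{-1/2}\|v_0\|_{L^2}$, for all time and with no regularity of $v_0$. On the whole half plane the modes of \cite{GGN} grow like $\exp(c\nu^{-1/4}t)$, and the estimates of \cite{GMM,CWZ} require Gevrey data.

\item The speed $V$ and the factor $R$ are probably not optimal. Formal asymptotics \cite{Smith} suggest a speed of order $R^{-1/4}$ for the rear of the wave packet.

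\item The constant $R_0$ comes from a compactness argument and is not explicit. We do not treat moderate Reynolds numbers, three-dimensional perturbations or the nonlinear problem.
\end{enumerate}
\end{remark}

Below, $\|\cdot\|$ is the norm of $L^2(\R_+)$. The notation $X\lesssim Y$ means $X\le CY$ with $C$ depending only on $U$. We use the following consequences of (C) without comment:
\[
0\le yU'\le U\le1,\qquad U\gtrsim\min(y,1),\qquad (1-U)+U'\lesssim(1+y)^{-5}.
\]

\section{Sketch of the proof}

If $v_0$ vanishes for $x<0$, its Fourier transform in $x$ is holomorphic in $\im\al<0$. As in the method of Briggs \cite{Briggs}, we move the inverse Fourier integral off the real axis. The point is to find a path on which the Orr--Sommerfeld operator is stable. We show that one fixed ray works for every concave profile.

\subsection{Reformulation of the problem}

For $\al>0$, write the Fourier transform of $v$ as $(\pa_y\psi,-i\al\psi)$. Set
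\[
r=|\al|,\qquad \Delta_\al=\pa_y^2-\al^2,\qquad \|\psi\|_r^2=\|\psi'\|^2+r^2\|\psi\|^2 .
\]
Then $L$ induces an operator $L_\al$ on $H^1_0(\R_+)$, and $\|\cdot\|_r$ is the energy norm. For $\mu\in\mathbb C$ we put
\begin{equation}\label{param}
\si=i\al R,\qquad n=|\si|=rR,\qquad \la=R\mu+\al^2,
\end{equation}
and we consider the Orr--Sommerfeld problem
\begin{equation}\label{OS}
\left\{\begin{aligned}
&(\la+\si U-\pa_y^2)\om-\si U''\psi=\Delta_\al g,\\
&\om=\Delta_\al\psi,\qquad \psi\in H^2(\R_+),\qquad \psi(0)=\psi'(0)=0,
\end{aligned}\right.
\end{equation}
with $g\in H^1_0(\R_+)$. When it is uniquely solvable, we write $T(\al,\mu)g=R\psi$. For $\al>0$ we have $T(\al,\mu)=(\mu+L_\al)^{-1}$.

Problem \eqref{OS} also makes sense for complex $\al$. We fix the angle $\theta\in(\pi/5,\pi/4)$ given by Lemma \ref{lem:cone}, which does not depend on $U$, and we set
\[
\Sigma=\{\al\ne0:-\theta\le\arg\al\le0\},\qquad \Gamma=\{re^{-i\theta}:r>0\}.
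\]
On $\Gamma$ we have
\begin{equation}\label{ray}
\re\si=n\sin\theta>\frac n2,\qquad \re\al^2=r^2\cos2\theta>0 .
\end{equation}

\subsection{Resolvent estimates}

On $\Gamma$ the transport term $\si U$ is dissipative, and there is no critical layer. This dissipation vanishes at the wall, however, and the term $\si U''\psi$ is of the same size. The sign of $U''$ must therefore be used.

For $|\la|\gg n$, problem \eqref{OS} is a perturbation of the Stokes problem. For bounded $n$ it is close to the linearized Prandtl equation. There we show that the modulus of the velocity is convex in $y$, which rules out decaying solutions. For large $n$ we adapt the two steps of \cite{CWZ}.

\smallskip
\noindent{\bf Step 1.} The part with Navier-slip boundary condition.

We split off a part of the vorticity that vanishes at the wall. As $n\to\infty$ it is governed by the Rayleigh equation. For real $\al$, the multiplier $\bar\om/U''$ makes the nonlocal term disappear. On $\Gamma$ it leaves a multiple of
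\[
\int_0^\infty\frac{U|\om|^2}{-U''}\,dy-\|\psi'\|^2+r^2\|\psi\|^2 .
\]
Concavity makes this flux positive, so inviscid waves only travel downstream.

The flux degenerates for long waves, where $\psi\approx U$ is almost neutral. For this reason we do not invert the full Navier-slip operator, as is done in \cite{CWZ}. We keep $\si U''\psi$ as a source and use the multiplier only in the limit. This also allows $U''$ to vanish.

\smallskip
\noindent{\bf Step 2.} The boundary layer corrector.

The rest of the vorticity is a multiple of a corrector $w$ with $w(0)=1$, which is close to an Airy function. Its interaction with the mode $\psi\approx U$ gives, to leading order, the lower-branch dispersion relation \cite{Smith}
\[
w'(0)=\al\si\int_0^\infty w\,dy .
\]
For real $\al$, the unstable roots of this relation are the Tollmien--Schlichting waves. When $\arg\al=-\pi/4$, the number $\al\si$ is positive, while $-w'(0)/\int w$ has nonnegative real part. So there are no unstable roots for angles near $\pi/4$.

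\subsection{Semigroup estimates}

The resolvent estimates show that $e^{-tL_\al}$ extends to $\Sigma$ and decays like $\exp(-\delta rR^{-1/2}t)$ on $\Gamma$. This is done in Section \ref{sec:semi}. In Section \ref{sec:proof} we rotate the Fourier integral onto $\Gamma$ and obtain both theorems.

\section{Resolvent estimates for complex wave numbers}

\subsection{The key estimate}

\begin{theorem}\label{thm:res}
There are $R_0\ge1$ and $\delta\in(0,1)$ such that the following holds. If $R\ge R_0$, $\al\in\Gamma$ and $\re\mu\ge-\delta rR^{-1/2}$, then \eqref{OS} has a unique solution for every $g\in H^1_0(\R_+)$, and
\begin{equation}\label{res}
\|\psi\|_r\lesssim r^{-1}\|g\|_r .
\end{equation}
\end{theorem}

\begin{proof}
We take $\delta\le\frac12\cos2\theta$. Since $rR^{1/2}=(n^{2/3})^{3/4}(r^2)^{1/4}\le n^{2/3}+r^2$, the assumption on $\mu$ implies
\begin{equation}\label{relam}
\re\la\ge\tfrac12r^2\cos2\theta-\delta n^{2/3},\qquad \re\la\ge-nR^{-1/2}.
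\end{equation}
Let $C_1$ and $\eta$ be as in Proposition \ref{prop:large}. We choose $n_0$ and $\delta$ by Proposition \ref{prop:nonslip}, and then $R_0$ by Proposition \ref{prop:long}.

If $|\la|\ge C_1n$, then $|\arg\la|\le\pi/2+\eta$ by \eqref{relam}, and Proposition \ref{prop:large} applies. If $|\la|\le C_1n$, one of the other two propositions applies. Since $n\ge r$, every solution satisfies \eqref{res}.

Problem \eqref{OS} is uniquely solvable for large real $\mu$, by Proposition \ref{prop:large}. If it is uniquely solvable at a point $\mu_0$ of the half plane, then \eqref{res} and a Neumann series give unique solvability in a disk around $\mu_0$ whose radius does not depend on $\mu_0$. Hence it is uniquely solvable in the whole half plane, and $T(\al,\mu)$ is holomorphic in $\mu$.
\end{proof}

\subsection{Estimates for large $|\la|$}

For $\psi,\phi\in H^2_0(\R_+)$, define
\begin{align*}
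\fa_\la(\psi,\phi)&=\int_0^\infty\big(\psi''\bar\phi''+(\la+\al^2)\psi'\bar\phi'+\la\al^2\psi\bar\phi\big)dy,\\
\fb_U(\psi,\phi)&=\int_0^\infty\big((U\psi'-U'\psi)\bar\phi'+\al^2U\psi\bar\phi\big)dy .
\end{align*}
We write $\fb_1$ and $\fb_{U-1}$ for the second form with $U$ replaced by $1$ and $U-1$. Then \eqref{OS} is equivalent to
\begin{equation}\label{weak}
\fa_\la(\psi,\phi)+\si\fb_U(\psi,\phi)=\fb_1(g,\phi)\qquad\text{for all }\phi\in H^2_0(\R_+).
\end{equation}

\begin{proposition}\label{prop:large}
Let $\eta=\pi/4-\theta$. There is $C_1\ge1/\sin\eta$ such that, if $\al\in\Sigma$, $|\arg\la|\le\pi/2+\eta$ and $|\la|\ge C_1n$, then \eqref{OS} has a unique solution, and
\[
\|\psi\|_r\lesssim|\la|^{-1}\|g\|_r .
\]
The solution operator is holomorphic in $(\al,\la)$.
\end{proposition}

\begin{proof}
The four numbers $1,\la,\al^2,\la\al^2$ lie in a sector of opening at most $\pi/2+\eta+2\theta<\pi$. Hence there is $\zeta$ with $|\zeta|=1$ such that
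\begin{equation}\label{stokes}
\re\big(\zeta\,\fa_\la(\psi,\psi)\big)\gtrsim\|\psi''\|^2+|\la|\,\|\psi\|_r^2 .
\end{equation}
Hardy's inequality and $yU'\le1$ give $|\fb_U(\psi,\phi)|\lesssim\|\psi\|_r\|\phi\|_r$. So the left side of \eqref{weak} is coercive when $C_1$ is large, and the Lax--Milgram theorem applies. All the forms are polynomials in $(\al,\la)$.
\end{proof}

\subsection{Estimates for $|\la|\le C_1n$ and bounded $n$}

\begin{proposition}\label{prop:long}
For every $n_0\ge1$ there are $R_0$ and $C$ with the following property. If $R\ge R_0$, $\al\in\Gamma$, $n\le n_0$, $|\la|\le C_1n$ and $\re\la\ge-nR^{-1/2}$, then every solution of \eqref{OS} satisfies $\|\psi\|_r\le Cn^{-1}\|g\|_r$.
\end{proposition}

\begin{proof}
Let $R\ge\max(16,n_0)$, so that $r\le1$ and $\re(\la+\si)\ge n/4$. Put $E^2=\|\psi''\|^2+n\|\psi\|_r^2$. We have $\fa_\la+\si\fb_U=\fa_{\la+\si}+\si\fb_{U-1}$. Taking $\phi=\psi$ in \eqref{weak} and using \eqref{stokes} for $\la+\si$, we get
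\begin{equation}\label{E}
E^2\lesssim n^{-1}\|g\|_r^2+n\int_0^\infty(1+y)^{-5}\big(|\psi|^2+|\psi'|^2\big)dy .
\end{equation}
The boundary conditions give $|\psi'|\le y^{1/2}E$ and $|\psi|\le y^{3/2}E$.

It suffices to prove $E\le Cn^{-1/2}\|g\|_r$ for large $R$. If this fails, there is a sequence with $R\to\infty$, $E=1$ and $n^{-1/2}\|g\|_r\to0$. Then $r\to0$. Along a subsequence, $\la\to\la_*$ with $\re\la_*\ge0$, $\si\to\si_*$, and $\psi\to\psi_*$ in $C^1_{\rm loc}([0,\infty))$. By \eqref{E} and dominated convergence, $\si_*\ne0$ and $\psi_*\neq0$.

The function $u=\psi_*'$ belongs to $H^1_0(\R_+)$, because $n$ stays away from zero. Passing to the limit in \eqref{weak}, we find that
\[
-u''+(\la_*+\si_*U)u-\si_*U'\psi_*
\]
is constant. It also lies in $H^{-1}(\R_+)$, so the constant is zero. By \eqref{ray} and Lemma \ref{lem:prandtl} below, $u=0$. This contradicts $\psi_*\ne0$.
\end{proof}

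The next lemma is the stability of the linearized Prandtl equation on the ray.

\begin{lemma}\label{lem:prandtl}
Let $\re\la\ge0$ and $\re\si>|\si|/2$. If $u\in C^2([0,\infty))$ is bounded and
\[
u''=(\la+\si U)u-\si U'\int_0^yu,\qquad u(0)=0,
\]
then $u=0$.
\end{lemma}

\begin{proof}
If $u'(0)=0$, this is uniqueness for a linear ordinary differential equation. Suppose that $u'(0)\ne0$. Put $m=|u|$ and $\kappa=\re\si/|\si|>1/2$. Since $m(y)\sim|u'(0)|y$ as $y\to0$, the inequalities
\[
m(y)>0,\qquad \int_0^ym<\kappa\,y\,m(y)
\]
hold on a maximal interval $(0,y_*)$ with $y_*>0$. On this interval, since $yU'\le U$,
\[
m''\ge\frac{\re(u''\bar u)}{m}\ge|\si|\Big(\kappa Um-U'\int_0^ym\Big)\ge0 .
\]
Thus $m$ is convex with $m(0)=0$. This gives $m(y)\ge|u'(0)|y$ and $\int_0^ym\le\frac12ym(y)$ up to $y=y_*$. Hence $y_*=\infty$ and $u$ is unbounded, a contradiction.
\end{proof}

\subsection{Estimates for $|\la|\le C_1n$ and large $n$}

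In this subsection we assume that
\begin{equation}\label{stand}
\al\in\Gamma,\qquad |\la|\le C_1n,\qquad \re\la\ge\tfrac12r^2\cos2\theta-\delta n^{2/3},
\end{equation}
with $n$ large and $\delta$ small. We put
\[
\cA=\la+\si U-\pa_y^2,\qquad \ell=\big(|\la|+n^{2/3}\big)^{-1/2}.
\]
The number $\ell$ is the thickness of the viscous sublayer. By \eqref{stand},
\begin{equation}\label{ell}
n\ell^3\le1,\qquad \ell\lesssim(1+r)^{-1}.
\end{equation}

Let $\vartheta=\pi/8$ if $\im\la\ge0$, and $\vartheta=-\pi/8$ otherwise. Since $\arg\si\in(\pi/4,\pi/3)$, we have $\re(e^{-i\vartheta}\si)\gtrsim n$. Also $\re(e^{-i\vartheta}\la)\ge\frac13|\la|-2\delta n^{2/3}$. We use the elementary inequality
\begin{equation}\label{poinc}
n^{2/3}\|\chi\|^2\lesssim\|\chi'\|^2+n\int_0^\infty U|\chi|^2dy,\qquad \chi\in H^1(\R_+),\ n\ge1 .
\end{equation}
For small $\delta$ it follows that
\begin{equation}\label{coer}
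\re\Big(e^{-i\vartheta}\int_0^\infty\big(|\chi'|^2+(\la+\si U)|\chi|^2\big)dy\Big)\gtrsim\|\chi'\|^2+\ell^{-2}\|\chi\|^2 .
\end{equation}

\subsubsection{The part with Navier-slip boundary condition}

By \eqref{coer}, $\cA$ is an isomorphism from $H^1_0(\R_+)$ onto $H^{-1}(\R_+)$. We denote its inverse by $\cA^{-1}$, and we put $b(y)=(1+y^2)^{-3/2}$.

\begin{lemma}\label{lem:slip}
The following estimates hold.
\begin{enumerate}
\item $\|\cA^{-1}\Delta_\al g\|\lesssim\ell\|g\|_r$.
\item If $|F|\le K\,nUb$ on $\R_+$, then $|\cA^{-1}F|\lesssim Kb$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $h=\cA^{-1}\Delta_\al g$, estimate \eqref{coer} gives
\[
\|h'\|^2+\ell^{-2}\|h\|^2\lesssim\|g'\|\|h'\|+r^2\|g\|\|h\| .
\]
Since $r\lesssim\ell^{-1}$, this proves (1).

For (2) we construct a barrier. We have $b''=(12y^2-3)(1+y^2)^{-7/2}$. So $|b''|\le12b$ everywhere, $b''\le0$ on $[0,\frac12]$, and $-b''\gtrsim1$ on $[0,\frac14]$. For large $n$, this gives
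\[
-b''+\re\si\,Ub\ge\tfrac14nUb .
\]
The function $b_n(y)=b(n^{1/3}y)$ satisfies $b_n\le b$ and $-b_n''\gtrsim n^{2/3}$ for $y\le n^{-1/3}/4$. For larger $y$ it satisfies $|b_n''|\le12n^{2/3}b\lesssim nUb$. Hence $B=K_0b+b_n$, with a large constant $K_0$, obeys
\[
-B''+\re\si\,UB\gtrsim(n^{2/3}+nU)b .
\]
Since $B\lesssim b$ and $\re\la\ge-\delta n^{2/3}$, we get $-B''+\re(\la+\si U)B\gtrsim nUb$ for small $\delta$.

By Kato's inequality \cite{Kato}, $\chi=\cA^{-1}F$ satisfies $-|\chi|''+\re(\la+\si U)|\chi|\le|F|$. The real operator on the left is coercive by \eqref{poinc}. Testing against $(|\chi|-CKB)_+$ with $C$ large shows that $|\chi|\le CKB$.
\end{proof}

The inviscid limit of this part is controlled by the following lemma. The Hardy inequality in its proof is the quotient identity that is familiar from steady boundary layers; see \cite{GI}.

\begin{lemma}\label{lem:ray}
Let $\al\in\Gamma$, and let $c\in\mathbb C$ satisfy $\re(-i\al c)\ge0$. If $\psi\in H^2(\R_+)\cap H^1_0(\R_+)$ solves
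\[
(U-c)\Delta_\al\psi=U''\psi,
\]
then $\psi=0$.
\end{lemma}

\begin{proof}
We have $\re\big(i\al(U-c)\big)\ge rU\sin\theta$, so $|U-c|\ge U\sin\theta$. Hence $\xi=\psi/(U-c)$ is bounded. Put $W=-U''\ge0$, so that $\Delta_\al\psi=-W\xi$. Integrating by parts,
\begin{equation}\label{rayid}
\|\psi'\|^2+\bar\al^2\|\psi\|^2=\int_0^\infty W\psi\bar\xi\,dy=\int_0^\infty W(U-c)|\xi|^2dy .
\end{equation}
We multiply by $i\al$ and take the real part. Since $\re(i\al)=r\sin\theta$ and $\re(i\al\bar\al^2)=-r^3\sin\theta$, we obtain
\begin{equation}\label{flux}
I:=\int_0^\infty WU|\xi|^2dy\le\|\psi'\|^2-r^2\|\psi\|^2 .
\end{equation}

On the other hand, for $\phi\in C_c^\infty(0,\infty)$,
\[
\|\phi'\|^2-\int_0^\infty\frac WU|\phi|^2dy=\int_0^\infty U^2\Big|\Big(\frac\phi U\Big)'\Big|^2dy\ge0 .
\]
By density, $\int WU^{-1}|\psi|^2\le\|\psi'\|^2$. We take the real part of \eqref{rayid} and use $\re\al^2>0$ and the Cauchy--Schwarz inequality. This gives $\|\psi'\|^2\le I^{1/2}\|\psi'\|$, so $\|\psi'\|^2\le I$. Together with \eqref{flux}, this forces $\psi=0$.
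\end{proof}

\subsubsection{The boundary layer corrector}

For $\theta'\in[\pi/5,\pi/4]$, define the compact set
\[
\cK_{\theta'}=\big\{(\tilde\la,\tilde\si):\ \re\tilde\la\ge0,\ \ \tilde\si=|\tilde\si|e^{i(\pi/2-\theta')},\ \ |\tilde\la|+|\tilde\si|^{2/3}=1\big\}.
\]
For $(\tilde\la,\tilde\si)\in\cK_{\theta'}$, let $\tilde w$ be the decaying solution of
\begin{equation}\label{airy}
\tilde w''=(\tilde\la+\tilde\si z)\tilde w\quad(z>0),\qquad \tilde w(0)=1 .
\end{equation}
It is a rescaled Airy function if $\tilde\si\ne0$, and an exponential if $\tilde\si=0$.

\begin{lemma}\label{lem:w}
There is a unique $w\in L^2(\R_+)$ with $\cA w=0$ and $w(0)=1$. Every $L^2$ solution of $\cA w=0$ is a multiple of it. For some $c_1>0$,
\begin{equation}\label{wdecay}
|w(y)|\lesssim e^{-c_1y/\ell}.
\end{equation}
Consider a sequence of parameters satisfying \eqref{stand}, with $n\to\infty$ and $\delta\to0$. Along a subsequence, $(\ell^2\la,\ell^3\si)$ converges to a point $(\tilde\la,\tilde\si)\in\cK_\theta$, and $w(\ell z)\to\tilde w(z)$ in $C^1_{\rm loc}([0,\infty))$.
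\end{lemma}

\begin{proof}
An $L^2$ solution lies in $H^2$. By \eqref{coer} it vanishes if its boundary value does. For existence, take a cutoff $\rho$ with $\rho(0)=1$ and support in $[0,1]$. Put $w=\rho(y/\ell)+w_1$, where $w_1=-\cA^{-1}\cA\big(\rho(y/\ell)\big)$. Here $\cA(\rho(y/\ell))$ is $O(\ell^{-2})$ and is supported in $[0,\ell]$.

We test the equation for $w_1$ against $e^{2\varphi}w_1$, where $\varphi=c_1\min(y,Y)/\ell$. For small $c_1$, the terms containing $\varphi'$ are absorbed by \eqref{coer}. Letting $Y\to\infty$, we get
\[
\ell\,\|(e^{c_1y/\ell}w_1)'\|^2+\ell^{-1}\|e^{c_1y/\ell}w_1\|^2\lesssim1,
\]
which implies \eqref{wdecay}.

Finally, $w(\ell z)$ solves a second order equation with potential $\ell^2\la+\ell^3\si\,U(\ell z)/\ell$, and $U(\ell z)/\ell\to z$ locally uniformly. The last statement follows from \eqref{wdecay} and the Arzel\`a--Ascoli theorem.
\end{proof}

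\subsubsection{Estimates for the nonslip boundary condition}

We now put the two parts together. We argue by contradiction, as is usual for limiting absorption principles; see for instance \cite{WZZ}.

\begin{proposition}\label{prop:nonslip}
There are $n_0\ge1$ and $\delta>0$ such that, if $n\ge n_0$ and \eqref{stand} holds, then every solution of \eqref{OS} satisfies $\|\psi\|_r\lesssim r^{-1}\|g\|_r$.
\end{proposition}

\begin{proof}
{\bf Step 1. Decomposition.} By Lemma \ref{lem:w}, there is $\om_0\in\mathbb C$ such that
\begin{equation}\label{dec}
\om=\om_0w+\chi+h,\qquad \chi=\cA^{-1}(\si U''\psi),\qquad h=\cA^{-1}\Delta_\al g .
\end{equation}
Put
\[
N=\ell|\om_0|+\|\psi/y\|_{L^\infty}.
\]
Since $y|U''|\lesssim(1+y)^{-3}Ub$, Lemma \ref{lem:slip} gives
\begin{equation}\label{chih}
|\chi|\lesssim Nb,\qquad \|h\|\lesssim\ell\|g\|_r .
\end{equation}

Let $\cG_\al$ be the inverse of $\Delta_\al$ with the Dirichlet condition. Its kernel is
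\[
-\al^{-1}e^{-\al\max(y,z)}\sinh\big(\al\min(y,z)\big),
\]
which is bounded by $C\min(y,z,r^{-1})e^{-r\cos\theta|y-z|}$. This bound, the energy estimate and Hardy's inequality give
\begin{equation}\label{green}
\Big\|\frac{\cG_\al f}{y}\Big\|_{L^\infty}\lesssim\int_0^\infty\frac{|f(z)|}{1+rz}\,dz,\qquad
\|\cG_\al f\|_r\lesssim\min\big(\|yf\|,\ r^{-1}\|f\|\big).
\end{equation}
We have $\psi=\cG_\al\om$, and the condition $\psi'(0)=0$ reads
\begin{equation}\label{noslip}
\int_0^\infty\om\,e^{-\al y}dy=0 .
\end{equation}
By \eqref{wdecay}, \eqref{chih} and \eqref{green}, $\|\psi\|_r\lesssim N+r^{-1}\|g\|_r$. It therefore suffices to prove
\begin{equation}\label{claim}
N\lesssim r^{-1/2}(1+r)^{-1}\|g\|_r
\end{equation}
for large $n$ and small $\delta$.

Suppose that \eqref{claim} fails. Then there is a sequence of solutions with
\begin{equation}\label{seq}
n\to\infty,\qquad \delta\to0,\qquad N=1,\qquad r^{-1/2}(1+r)^{-1}\|g\|_r\to0 .
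\end{equation}
We omit the index and pass to subsequences freely. By \eqref{ell} and \eqref{chih}, $\ell\to0$ and $r^{-1/2}\|h\|\to0$. So \eqref{green} gives
\begin{equation}\label{N}
1=N\lesssim\ell|\om_0|+\int_0^\infty\frac{|\chi|}{1+rz}\,dz+o(1).
\end{equation}
We may assume that $w(\ell z)\to\tilde w(z)$ as in Lemma \ref{lem:w}, and that $\ell\om_0\to a$. We may also assume that $r\to\infty$ or that $r$ is bounded.

\smallskip
{\bf Step 2. Short waves.} Suppose that $r\to\infty$. By \eqref{ell}, we may assume that $\ell\al\to\tilde\al$, with $\re\tilde\al\ge0$. The contributions of $\chi$ and $h$ to \eqref{noslip} tend to zero. Hence
\[
a\int_0^\infty\tilde w\,e^{-\tilde\al z}dz=0,
\]
and $a=0$ by Lemma \ref{lem:mass}. The integral in \eqref{N} also tends to zero, so \eqref{N} is violated.

\smallskip
{\bf Step 3. The inviscid limit.} From now on $r$ is bounded, so $\|h\|\to0$. We may assume that
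\[
\al\to\al_*\in\Gamma\cup\{0\},\qquad -\la/\si\to c,\qquad \chi\rightharpoonup\chi_*\ \text{ weakly-$*$ in }L^\infty .
\]
Then $|\chi_*|\lesssim b$. By \eqref{stand}, $\re(-ie^{-i\theta}c)\ge0$, and so $|U-c|\ge U\sin\theta$. Put $A=a\int_0^\infty\tilde w\,dz$.

Since $\psi(0)=\psi'(0)=0$, we have $\psi(y)=\int_0^y\al^{-1}\sinh(\al(y-z))\,\om(z)\,dz$. By \eqref{dec}, $\psi$ converges locally uniformly to
\begin{equation}\label{volt}
\psi_*(y)=A\,\frac{\sinh\al_*y}{\al_*}+\int_0^y\frac{\sinh\al_*(y-z)}{\al_*}\,\chi_*(z)\,dz,
\end{equation}
where the quotients are read as limits if $\al_*=0$. In particular $\psi_*(0)=0$ and $\psi_*'(0)=A$. Passing to the limit in $\psi=\cG_\al\om$ also gives $\psi_*=\cG_{\al_*}\chi_*$, where $\cG_0$ has kernel $-\min(y,z)$. Finally, we divide $\cA\chi=\si U''\psi$ by $\si$ and pass to the limit in distributions. This gives
\begin{equation}\label{limray}
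(U-c)\chi_*=U''\psi_*,\qquad \chi_*=\Delta_{\al_*}\psi_* .
\end{equation}

We claim that $A\ne0$. Suppose that $A=0$. Then $a=0$ by Lemma \ref{lem:mass}. By \eqref{limray}, $|\chi_*|\lesssim|\psi_*|/y$, so \eqref{volt} and Gronwall's inequality give $\psi_*=0$. For $y\le1$ we have
\[
\frac{|\psi(y)|}{y}\lesssim\int_0^y|\om|\,dz\lesssim o(1)+y .
\]
Hence $\psi/y\to0$ locally uniformly on $[0,\infty)$. Since also $|\psi|\le y$, the quotient $|U''\psi|/(Ub)$ tends to zero uniformly. Lemma \ref{lem:slip} gives $\|\chi\|_{L^1}\to0$, which contradicts \eqref{N}. So $A\ne0$.

If $\al_*\ne0$, then $\psi_*=\cG_{\al_*}\chi_*\in H^2\cap H^1_0$. By \eqref{limray} and Lemma \ref{lem:ray}, $\psi_*=0$. This contradicts $\psi_*'(0)=A\ne0$. Hence $\al_*=0$.

It follows that $\psi_*$ is bounded and that $\psi_*'\to0$ at infinity. By \eqref{limray}, the function $(U-c)\psi_*'-U'\psi_*$ is constant, and so it vanishes. At $y=0$ this gives $cA=0$. Therefore
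\begin{equation}\label{disp}
c=0,\qquad \psi_*=AU .
\end{equation}

\smallskip
{\bf Step 4. Long waves.} We derive a form of the vorticity boundary condition of \cite{Anderson,Maekawa}. The function $\om-h=\om_0w+\chi$ lies in $H^2$ and solves $\cA(\om-h)=\si U''\psi$. We integrate this equation against $e^{-\al y}$. We use \eqref{noslip} and the identity
\[
\int_0^\infty(U\om-U''\psi)e^{-\al y}dy=-2\al\int_0^\infty U'\psi\,e^{-\al y}dy .
\]
The result is
\begin{equation}\label{wall}
\om_0w'(0)+\chi'(0)+\al\om_0=2\al\si\int_0^\infty U'\psi\,e^{-\al y}dy+\int_0^\infty(\la-\al^2+\si U)h\,e^{-\al y}dy .
\end{equation}
We multiply \eqref{wall} by $\ell^2$ and examine each term.

The first term tends to $a\tilde w'(0)$. Green's formula gives $\chi'(0)=\si\int U''\psi w\,dy=O(n\ell^2)$, so $\ell^2\chi'(0)=O(\ell)$. Also $\ell^2\al\om_0=O(\ell)$. By \eqref{ell}, \eqref{chih} and \eqref{seq}, the last term is bounded by
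\[
C\ell^2n\,r^{-1/2}\|h\|\lesssim r^{-1/2}\|g\|_r\to0 .
\]
By \eqref{disp} and dominated convergence, $2\int U'\psi e^{-\al y}dy\to2A\int UU'dy=A$. Thus
\[
a\tilde w'(0)+o(1)=\ell^2\al\si\,(A+o(1)),\qquad \ell^2\al\si=\ell^2rn\,e^{i(\pi/2-2\theta)} .
\]
Since $A\ne0$, the sequence $\ell^2rn$ is bounded. Let $\kappa\ge0$ be a limit point. Dividing by $a\neq0$, we find
\[
\tilde w'(0)=\kappa\,e^{i(\pi/2-2\theta)}\int_0^\infty\tilde w\,dz .
\]
This is excluded by Lemma \ref{lem:cone}. Hence \eqref{claim} holds.
\end{proof}

\section{Semigroup estimates}\label{sec:semi}

In this section, operator norms are taken with respect to $\|\cdot\|_r$. Put $\mu'=\mu+\al^2/R$, so that $\la=R\mu'$. Proposition \ref{prop:large} says that, for $\al\in\Sigma$,
\begin{equation}\label{sect}
\|T(\al,\mu)\|\lesssim|\mu'|^{-1}\qquad\text{if }\ |\arg\mu'|\le\frac\pi2+\eta,\quad |\mu'|\ge C_1r .
\end{equation}
For $t>0$ we define
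\begin{equation}\label{S}
S(t,\al)=\frac1{2\pi i}\int_{\mathcal C}e^{\mu t}\,T(\al,\mu)\,d\mu .
\end{equation}
Here $\mathcal C$ is the boundary, oriented upwards, of $\{|\arg\mu'|\le\pi/2+\eta,\ |\mu'|\ge\varrho\}$, with any $\varrho\ge C_1r$. The operator $S(t,\al)$ is holomorphic in $\al$, and it equals $e^{-tL_\al}$ for $\al>0$. By the resolvent identity, it is a semigroup in $t$.

\begin{proposition}\label{prop:semi}
Let $R\ge R_0$ and $t>0$, with $R_0$ and $\delta$ as in Theorem \ref{thm:res}.
\begin{enumerate}
\item For $\al\in\Sigma$,
\[
\|S(t,\al)\|+\frac{\|\pa_tS(t,\al)\|}{r^2/R+r+1/t}\lesssim\exp\Big(C_1rt-\frac{r^2t\cos2\theta}{R}\Big).
\]
\item For $\al\in\Gamma$,
\[
\|S(t,\al)\|\lesssim R\,e^{-\delta rR^{-1/2}t},\qquad
\|\pa_tS(t,\al)\|\lesssim R\Big(r+\frac1t\Big)e^{-\delta rR^{-1/2}t/2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), take $\varrho=C_1r+1/t$ in \eqref{S}. Then use \eqref{sect} and $\re\al^2\ge r^2\cos2\theta$.

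Let $C_2=(C_1+1)/\cos2\theta$. If $rt\le1$ or $r\ge C_2R$, the first estimate in (2) follows from (1). So we assume that $rt\ge1$ and $r\le C_2R$. Then $|\mu'-\mu|\le C_2r$. By \eqref{sect}, there is $C_3$ such that
\begin{equation}\label{sect2}
\|T(\al,\mu)\|\lesssim|\mu|^{-1}\qquad\text{if }\ |\arg\mu|\le\frac{\pi+\eta}2,\quad |\mu|\ge C_3r .
\end{equation}
We enlarge $C_3$ so that the points $\mu_\pm=-\delta rR^{-1/2}\pm iC_3r$ lie in this region.

By Theorem \ref{thm:res} and \eqref{sect}, we may replace $\mathcal C$ by the segment $[\mu_-,\mu_+]$ together with the half lines $\mu_\pm+se^{\pm i(\pi+\eta)/2}$, $s\ge0$. On the segment, $\|T\|\lesssim R/r$ by Theorem \ref{thm:res}. On the half lines we use \eqref{sect2}. Therefore
\[
\|S(t,\al)\|\lesssim e^{-\delta rR^{-1/2}t}\Big(R+\int_0^\infty\frac{e^{-st\sin(\eta/2)}}{r+s}\,ds\Big)\lesssim R\,e^{-\delta rR^{-1/2}t}.
\]

For the derivative, put $\tau=\min(t/2,1/r)$. By (1), $\|\pa_tS(\tau,\al)\|\lesssim1/\tau$. It remains to write $\pa_tS(t,\al)=\pa_tS(\tau,\al)S(t-\tau,\al)$.
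\end{proof}

\section{Convective instability}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
By linearity we may assume that $v_0$ is real. The transform
\[
\hat v_0(\al,y)=\int_0^\infty e^{-i\al x}v_0(x,y)\,dx
\]
is holomorphic in $\im\al<0$ with values in $L^2(\R_+)$, and
\begin{equation}\label{data}
\|\hat v_0(re^{-i\theta})\|\le\int_0^\infty e^{-rs\sin\theta}\|v_0(s,\cdot)\|\,ds\lesssim r^{-1/2}\|v_0\|_{L^2(\Omega)} .
\end{equation}
Put $\psi_0(\al,y)=\int_0^y\hat v_{0,1}(\al,z)\,dz$. Since $v_0\in L^2_\sigma(\Omega)$, we have $\hat v_0=(\pa_y\psi_0,-i\al\psi_0)$. So $\psi_0(\al)\in H^1_0(\R_+)$ and $\|\psi_0(\al)\|_r=\|\hat v_0(\al)\|$. For $\al\in\Sigma$, define
\[
\hat v(t,\al)=(\pa_y,-i\al)\,S(t,\al)\psi_0(\al).
\]
For real $\al$ this is the Fourier transform of $v(t)$. Hence, for $t>0$,
\[
v(t,x,\cdot)=\frac1\pi\re\int_0^\infty e^{i\al x}\hat v(t,\al)\,d\al .
\]

Fix $t>0$ and $x\in\R$. By Proposition \ref{prop:semi}(1), $\|e^{i\al x}S(t,\al)\|$ is bounded on $\Sigma$ and has Gaussian decay in $|\al|$. For $\varepsilon>0$, Cauchy's theorem in $\Sigma\cap\{\im\al\le-\varepsilon\}$ shows that the integral of $e^{i\al x}\hat v(t,\al)$ over $\Sigma\cap\{\im\al=-\varepsilon\}$ equals its integral over $\Gamma\cap\{\im\al\le-\varepsilon\}$. As $\varepsilon\to0$, the function $\hat v_0(\cdot-i\varepsilon)$ converges to $\hat v_0$ in $L^2(\R;L^2(\R_+))$, so the first integral tends to the integral over $(0,\infty)$. The second converges by \eqref{data}. Thus
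\begin{equation}\label{rot}
v(t,x,\cdot)=\frac1\pi\re\int_\Gamma e^{i\al x}\hat v(t,\al)\,d\al .
\end{equation}

Define $V$ by $V\sin\theta=\delta R^{-1/2}$. On $\Gamma$ we have $|e^{i\al x}|=e^{rx\sin\theta}$. For $x<Vt$, Proposition \ref{prop:semi}(2) and \eqref{data} give
\[
\|v(t,x,\cdot)\|\lesssim R\int_0^\infty\!\!\int_0^\infty e^{-r(Vt-x+s)\sin\theta}\|v_0(s,\cdot)\|\,ds\,dr .
\]
Integrating in $r$ proves \eqref{kernel}. Estimate \eqref{upstream} follows from Hilbert's inequality. The rate $t^{-1/2}$ follows from \eqref{kernel} by the Cauchy--Schwarz inequality. The rate $t^{-1}$ follows when $\int\|v_0(s,\cdot)\|\,ds<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ribbon}]
We may assume that $f$ is real. Put $u(s)=e^{-sL}f$, so that
\[
v(t)=e^{i\beta t}\int_0^te^{-i\beta s}u(s)\,ds .
\]
We apply \eqref{rot} to $u$ and differentiate in time. Proposition \ref{prop:semi}(2) and \eqref{data} give, for $x\le Vs/4$,
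\begin{equation}\label{dt}
\|u(s,x,\cdot)\|+s\,\|\pa_su(s,x,\cdot)\|\le C_R\,s^{-1/2}\|f\|_{L^2(\Omega)} .
\end{equation}

Given $x_0$, choose $t_0\ge1$ with $Vt_0/4\ge x_0$. The integral of $e^{-i\beta s}u(s)$ over $(0,t_0)$ belongs to $L^2(\Omega)$. For $t_0\le t<t'$,
\[
\int_t^{t'}e^{-i\beta s}u\,ds=\Big[\frac{e^{-i\beta s}u}{-i\beta}\Big]_t^{t'}+\frac1{i\beta}\int_t^{t'}e^{-i\beta s}\pa_su\,ds .
\]
By \eqref{dt}, this is $O(t^{-1/2})$ in $L^2(\R_+)$, uniformly in $x\le x_0$ and in $t'$. Hence $v_\beta=\int_0^\infty e^{-i\beta s}u(s)\,ds$ exists and has the stated properties.
\end{proof}

We finally justify Remark \ref{rem}(1). Suppose that $-L_{\al_0}$ has an eigenvalue with real part $\gamma>0$, for some $\al_0>0$. By Plancherel's theorem and the continuity of $S(t,\al)$ in $\al$, we have $\|e^{-tL}\|\ge e^{\gamma t}$. Compactly supported fields are dense in $L^2_\sigma(\Omega)$, and $L$ commutes with translations in $x$. So $e^{-tL}$ has the same norm on the closed subspace of fields that vanish for $x<0$. The uniform boundedness principle on this subspace gives the required datum.

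\appendix

\section{Two properties of the Airy function}

We study the solution $\tilde w$ of \eqref{airy}, and we drop the tildes. Let $\cK$ be the union of the sets $\cK_{\theta'}$ for $\theta'\in[\pi/5,\pi/4]$. It is compact.

Estimate \eqref{coer} and the proof of Lemma \ref{lem:w} remain valid with $U(y)$ replaced by $y$ and $\ell=1$. They show that $w$ exists and decays exponentially, uniformly on $\cK$. They also show that $w'(0)$ and $\int w$ are continuous on $\cK$. Moreover $w'(0)\ne0$, because
\[
-w'(0)=\int_0^\infty\big(|w'|^2+(\la+\si z)|w|^2\big)dz .
\]

\begin{lemma}\label{lem:mass}
If $(\la,\si)\in\cK$ and $\re\al\ge0$, then $\int_0^\infty we^{-\al z}dz\ne0$.
\end{lemma}

\begin{proof}
If $\si=0$, the integral equals $1/(\sqrt\la+\al)$. Let $\si\ne0$, and suppose that the integral vanishes. Define
\[
P(z)=\int_z^\infty w(s)e^{-\al(s-z)}ds,\qquad Q(z)=\int_z^\infty P(s)e^{-\al(s-z)}ds .
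\]
Both functions decay exponentially, together with their derivatives. We have $P(0)=0$, $(\pa_z-\al)P=-w$ and $(\pa_z-\al)Q=-P$. By \eqref{airy}, the function $P''-(\la+\si z)P-\si Q$ is annihilated by $\pa_z-\al$. It decays, so it vanishes.

Kato's inequality now gives
\[
|P|''\ge\re\si\,z|P|-|\si|\int_z^\infty|P|\,ds .
\]
We multiply by $z$ and integrate over $\R_+$. The left side contributes $|P(0)|=0$, so
\[
0\ge\Big(\re\si-\frac{|\si|}2\Big)\int_0^\infty z^2|P|\,dz .
\]
Since $\re\si\ge|\si|\sin(\pi/5)>|\si|/2$, we get $P=0$. Then $w=0$, which is false.
\end{proof}

\begin{lemma}\label{lem:cone}
There is $\theta\in(\pi/5,\pi/4)$ such that
\[
w'(0)\ne\kappa\,e^{i(\pi/2-2\theta)}\int_0^\infty w\,dz\qquad\text{for all }(\la,\si)\in\cK_\theta\text{ and }\kappa\ge0 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:mass}, the function $F=-w'(0)/\int_0^\infty w\,dz$ is continuous and nonzero on $\cK$. We show that
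\begin{equation}\label{F}
|\arg F|\le\frac\pi2\qquad\text{on }\cK_{\pi/4}.
\end{equation}
By compactness it then follows that $|\arg F|<3\pi/4$ on $\cK_\theta$, for $\theta<\pi/4$ close to $\pi/4$. This proves the lemma, because the argument of $-e^{i(\pi/2-2\theta)}$ is within $\pi/10$ of $\pi$.

By continuity, it suffices to prove \eqref{F} when $\si\ne0$ and $\re\la>0$. Put $Z=\la\si^{-2/3}$. Since $\arg\si=\pi/4$, we have $\arg Z=\arg\la-\pi/6$, so $|\arg Z|<2\pi/3$. Moreover $w(z)=\Ai(Z+\si^{1/3}z)/\Ai(Z)$, and hence
\[
F=\si^{2/3}\Phi(Z),\qquad \Phi(Z)=\frac{-\Ai'(Z)}{\int_Z^\infty\Ai}.
\]
We claim that $\arg\Phi(Z)$ lies between $0$ and $\arg Z$. Then $\arg F$ lies between $\pi/6$ and $\arg\la$, and \eqref{F} follows.

By conjugation we may assume that $\arg Z\ge0$. Put $\zeta=\frac23Z^{3/2}$ and $\varphi=\arg\zeta\in[0,\pi)$. We use the classical formulas \cite[\S9.6]{NIST}
\[
\Ai(Z)=\frac{Z^{1/2}}{\pi\sqrt3}K_{1/3}(\zeta),\qquad \Ai'(Z)=-\frac{Z}{\pi\sqrt3}K_{2/3}(\zeta),
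\]
and, for $|\arg\zeta|<\pi$ and $q>-\frac12$, the representation \cite[\S7.3]{Watson}
\[
e^\zeta K_q(\zeta)=\frac{\sqrt{\pi/(2\zeta)}}{\Gamma(q+\frac12)}\int_0^\infty e^{-s}s^{q-1/2}\Big(1+\frac{s}{2\zeta}\Big)^{q-1/2}ds .
\]
Here $\Gamma(\cdot)$ is the gamma function. Since $\arg(1+s/(2\zeta))\in[-\varphi,0]$, the representation gives
\[
\arg\big(e^\zeta K_{1/3}(\zeta)\big)\in\Big[-\frac\varphi2,-\frac\varphi3\Big],\qquad
\arg\big(e^\zeta K_{2/3}(\zeta)\big)\in\Big[-\frac{2\varphi}3,-\frac\varphi2\Big].
\]
For $s\ge0$ we have $\arg(\zeta+s)\in[0,\varphi]$. Therefore
\[
J:=e^\zeta\int_\zeta^\infty K_{1/3}=\int_0^\infty e^{-s}\,\big(e^{\zeta+s}K_{1/3}(\zeta+s)\big)\,ds
\]
is nonzero, with argument in $[-\varphi/2,0]$. Since $d\zeta=Z^{1/2}dZ$, we have $\Phi(Z)=Z\,e^\zeta K_{2/3}(\zeta)/J$. As $\arg Z=2\varphi/3$, it follows that $\arg\Phi(Z)\in[0,2\varphi/3]$. This proves the claim.
\end{proof}

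\end{document}
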